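# Long time behaviour for finite energy solutions of the hyperelastic rod equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove soliton resolution for a family of non-integrable equations of Camassa-Holm type. If the parameter in the hyperelastic rod equation is nonnegative and below an absolute constant, then every conservative weak solution with $H^1$ data splits, uniformly on the line, into a finite or infinite train of smooth solitary waves. No condition of size, sign, symmetry or decay is imposed, and wave breaking is allowed.

## 1. Introduction

The equation
$$u_t-u_{xxt}+(2+\gamma)uu_x=\gamma(2u_xu_{xx}+uu_{xxx}),\qquad x\in\mathbb R,\tag{1.1}$$
is, after a rescaling of $u$, Dai's model for waves in a compressible hyperelastic rod [D]. Dai's parameter is $3\gamma/(2+\gamma)$. For $\gamma=1$, (1.1) is the Camassa-Holm (CH) equation [CH], the only member of the family which passes the integrability test of [I]. For $\gamma=0$ it is the equal width equation [MMC], that is, the Benjamin-Bona-Mahony (BBM) equation without its linear transport term. When $0\le\gamma<1$, (1.1) has smooth, orbitally stable solitary waves $c\Phi(x-ct)$ of every speed $c\ne0$, and when $\gamma>0$ smooth solutions can break in finite time [CS].

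McKean [M] predicted that CH solutions split into infinitely many peakons. After the multipeakon case [BSS], Li [L] analysed a class of infinite peakon trains by means of the Toda flow. The prediction was then proved for decaying data by inverse spectral theory [ET], [E]; see also [CEK]. These arguments need the Lax pair, as does the recent resolution theorem for the Benjamin-Ono equation [GGM].

Without integrability, resolution is known for some energy-critical wave equations under a symmetry assumption [DKM], [JL]. For equations like (1.1), the published results known to us are of two kinds. Those of the first kind concern solutions close to solitary waves: see [ED], [EM], [Mi], [CDM] for BBM, and [Mol], [CLLW] for CH. Those of the second kind give decay in a region $|x|\lesssim t^{1/2-}$ under an a priori $L^1$ bound [ACKM]. The lack of a non-integrable analogue of [ET] is pointed out in [ACKM].

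The goal of this work is to supply one. We show that there is an absolute constant $\gamma_0>0$ with the following property. If $0\le\gamma\le\gamma_0$ and $u$ is any conservative solution of finite energy, then there are speeds $c_j\neq0$ and positions $q_j(t)$, with $\dot q_j\to c_j$ and $|q_i-q_j|\to\infty$ for $i\ne j$, such that
$$\lim_{v\to0}\ \limsup_{t\to\infty}\Big\|u(t)-\sum_{|c_j|\ge v}c_j\Phi(\cdot-q_j(t))\Big\|_{L^\infty(\mathbb R)}=0 .\tag{1.2}$$
Moreover, for each $v>0$ the difference in (1.2) tends to zero in $H^1(|x|>vt)$. The constant $\gamma_0$ does not depend on the solution. We have not computed it, and the range $\gamma_0<\gamma<1$ is left open.

Our starting point is the mechanism behind the sorting property in [L], which goes back to Moser [Mo]. In Li's sector $\mathcal S_+$, formula (5.5) of [L] and the equations of motion show that
$$\int e^x(2u^2+u_x^2)\,dx\tag{1.3}$$
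is a constant multiple of $\sum_j\lambda_j^3\phi_j(1,0)^2e^{\lambda_jt}$. Hence (1.3) is a log-convex function of time, and its logarithmic derivative increases to the speed of the fastest peakon. The quantity (1.3) makes no reference to a spectrum, and we find that it is also log-convex for $\gamma=0$, by an exact sum of squares identity. A corrected form of this identity persists for small $\gamma>0$, although the perturbation is quasilinear and the data are arbitrarily large.

Section 2 fixes the class of solutions and derives the equations near a solitary wave. Section 3 contains the monotonicity formula and a Liouville theorem for solutions of any size. In Section 4 we localize the formula. This shows that a solitary wave cannot be slowed down by what follows it, even if the waves behind are large and have the same speed. In Section 5 we extract the solitary waves one at a time, starting from the right. There the use of limit profiles and of almost monotone localized energies follows Martel and Merle [MM] and its adaptation to BBM in [ED], [EM]. Section 6 treats the region $|x|=o(t)$ and completes the proof of (1.2).

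## 2. Conservative solutions and modulated solitary waves

Throughout, $0\le\gamma\le\frac12$, $A=1-\partial_x^2$ and $G=\frac12e^{-|x|}$. We identify a function $\varphi$ with the measure $\varphi\,dx$.

A *state* is a pair $(u,\mu)$, where $u\in H^1$ and $\mu\ge u_x^2$ is a finite measure. Its energy measure is $e=u^2+\mu$. For $\Psi\in H^2$, the pair
$$z=(u,\mu)\ominus\Psi=(u-\Psi,\ \mu-2\Psi'u_x+\Psi'^2)$$
is again a state. We write $(u,\mu)=\Psi\oplus z$, and we denote the energy measure of $z$ by $e(z)$ or $e[u-\Psi]$. It dominates $(u-\Psi)^2+(u-\Psi)_x^2$.

**Definition 2.1.** A *generalized solution* is a family of states of bounded energy, with $u$ continuous in $L^2$ and $\mu$ vaguely continuous in $t$, such that in the sense of distributions
$$u_t+\gamma uu_x+P_x=0,\qquad \mu_t+(\gamma u\mu)_x=2u_x(u^2-P),\qquad P=G*(u^2+\tfrac\gamma2\mu).\tag{2.1}$$
It is *conservative* if in addition $\mu=u_x^2$ for almost every $t$, and $\mathcal H_t+\mathcal J_x=0$, where
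$$\mathcal H=\tfrac{2+\gamma}3u^3+\gamma u\mu,\qquad \mathcal J=P^2-P_x^2+\gamma u^2P+\gamma^2u^2(\mu+\tfrac14u^2).\tag{2.2}$$

Every $u_0\in H^1$ generates a global conservative solution. For $\gamma=0$, (2.1) is an ordinary differential equation in $H^1$. For $\gamma>0$, Holden and Raynaud [HR] construct in Lagrangian variables a global solution of (2.1) with $\mu=u_x^2$ for almost every $t$. Along their characteristics $u$ has derivative $-P_x$, so the product rule gives
$$(u\mu)_t+(\gamma u^2\mu)_x=2uu_x(u^2-P)-P_x\mu .$$
This and (2.1) yield the conservation law for $\mathcal H$. We use that law only in Section 6.

Generalized solutions conserve the energy $E=e(\mathbb R)$. They are preserved by translations, by $u\mapsto cu(ct,x)$ and by $u\mapsto-u(t,-x)$. By (2.1) and the Arzelà-Ascoli theorem, a sequence of them with bounded energy has a subsequence along which $u$ converges locally uniformly and $\mu(t)$ converges vaguely, locally uniformly in $t$. The limit is again a generalized solution.

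Put $\kappa=(2+\gamma)/3$. The profile $\Phi=\Phi_\gamma$ is the positive even decaying solution of $(1-\gamma\Phi)\Phi'^2=\Phi^2(1-\kappa\Phi)$. With $\tau=-\Phi'/\Phi\in(-1,1)$ and $\Theta=\int_x^\infty\Phi$, we have
$$\Phi=\frac{1-\tau^2}{\kappa-\gamma\tau^2},\qquad \frac{dx}{d\tau}=\frac2{1-\tau^2}-\frac{2\gamma}{\kappa-\gamma\tau^2},\qquad \frac{d\Theta}{d\tau}=-\frac{2(\kappa-\gamma)}{(\kappa-\gamma\tau^2)^2}.\tag{2.3}$$
In particular $\Phi_0=\frac32\operatorname{sech}^2(x/2)$. Also $\Phi_\gamma-\Phi_0$ and its derivatives are $O(\gamma e^{-|x|})$, and $A\Phi=O(e^{-2|x|})$. We put $E_\Phi=\int\Phi A\Phi$.

Given $c(t)>0$ and $q(t)$, let $ds=c\,dt$ and
$$z=(\varepsilon,m)=\big(c^{-1}u(\cdot+q),\,c^{-2}\mu(\cdot+q)\big)\ominus\Phi,\qquad \alpha=\dot q/c-1,\qquad \beta=\dot c/c^2 .$$
Then (2.1) becomes
$$z_s=X(z)+\alpha X^{\rm tr}(z)-\beta X^{\rm sc}(z).\tag{2.4}$$
Here, with $P_z=G*(2\Phi\varepsilon+\gamma\Phi'\varepsilon_x+\varepsilon^2+\frac\gamma2m)$,
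$$\begin{aligned}
X_1&=(\varepsilon-\gamma\Phi\varepsilon-\tfrac\gamma2\varepsilon^2-P_z)_x,\\
X_2&=((1-\gamma\Phi-\gamma\varepsilon)m)_x-\gamma\Phi'm+2\varepsilon_x(2\Phi\varepsilon-\gamma\Phi''\varepsilon+\varepsilon^2-P_z),\\
X^{\rm tr}&=(\Phi'+\varepsilon_x,\ m_x+2\Phi''\varepsilon_x),\qquad X^{\rm sc}=(\Phi+\varepsilon,\ 2m+2\Phi'\varepsilon_x).
\end{aligned}$$
The equation for $\Phi$ makes the linear terms cancel in
$$B(z):=\int A\Phi\,X_1(z)=\int\Phi'(\varepsilon^2+\tfrac\gamma2m)+\tfrac\gamma2(A\Phi)'\varepsilon^2 .\tag{2.5}$$

Set
$$\Psi=c\Phi(\cdot-q),\qquad (w,\hat m)=(u,\mu)\ominus\Psi,\qquad \hat e=w^2+\hat m,\qquad \mathcal N=\int e^{-|x-q|}\,d\hat e .$$
As long as $\mathcal N$ is small, the implicit function theorem gives locally unique $C^1$ functions $c,q$ such that $\int\varepsilon A\Phi=\int\varepsilon A\Phi'=0$. We then say that the solution is *modulated*. Differentiating the two conditions, we obtain
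$$E_\Phi\,\beta=B(z),\qquad|\beta|\le C\mathcal N,\qquad|\alpha|\le C\mathcal N^{1/2}.\tag{2.6}$$
From (2.4) we also get the energy balance $\hat e_t+(F_0+F_1)_x=\Sigma$, where
$$\begin{gathered}
F_0=\gamma w\hat m+2w\,G*(w^2+\tfrac\gamma2\hat m)-\tfrac23(1-\gamma)w^3,\\
F_1=\gamma\Psi\hat e+2w\,G*(2\Psi w+\gamma\Psi_xw_x),\qquad|\Sigma|\le Ce^{-|x-q|}\big(\hat e+\mathcal N^{1/2}(|w|+|w_x|)\big).
\end{gathered}\tag{2.7}$$
For $\Psi=0$ the same balance holds with $F_1=\Sigma=0$.

Nonlocal terms will be estimated on the intervals $I_n=[n,n+1)$, using Young's inequality in the following form:
$$\text{convolution with }e^{-|n|}\text{ is bounded on }\ell^p(\varpi)\text{ if }|\varpi'|\le r\varpi\text{ and }r<p .\tag{2.8}$$
We fix the weights $\omega(x)=\min(e^{4x/3},e^{-x})$ and $\psi(x)=\int_{-\infty}^x\omega$.

**Lemma 2.2.** *Let $\lambda(x)=\hat e([x-1,x+1])^{1/2}$. There is an absolute constant $C_0\ge1$ such that for every $\ell$,*
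$$\int\omega(x-\ell)|F_0|\le C_0\int\omega(x-\ell)\,\lambda\,d\hat e .$$

*Proof.* Put $e_n=\hat e(I_n)$. Then $\int_{I_n}|F_0|\le Ce_n^{1/2}\sum_ke^{-|n-k|}e_k$. Hölder's inequality and (2.8) with $p=3/2$ bound the left side by $C\sum\omega(n-\ell)e_n^{3/2}$. Finally $e_n^{1/2}\le\lambda$ on $I_n$. $\square$

## 3. A monotonicity formula and a Liouville theorem

We write $\langle\varphi\rangle=\int e^x\varphi$ and $\|\varphi\|^2=\langle\varphi^2\rangle$, so that $\langle\varphi'\rangle=-\langle\varphi\rangle$. A state is *admissible* if $\langle e\rangle<\infty$. For such a state put $U=\int_x^\infty u$. The Cauchy-Schwarz and Hardy inequalities give
$$|U|\le e^{-x/2}\|u\|,\qquad\|U\|\le2\|u\|,\qquad\|U^2\|\le4\|u\|_{L^\infty}\|U\| .$$
Define
$$Y(u,\mu)=\big\langle2Uu^2-\tfrac23u^3-2u^2-(1-\gamma U)\mu+f(U)\big\rangle .\tag{3.1}$$
The function $f\in C^3_c(\mathbb R)$, with $f(0)=f'(0)=0$, is chosen in Lemma 3.3 and vanishes for $\gamma=0$. For a variation $(g,\nu)$ of $(u,\mu)$, with $\mathcal G=\int_x^\infty g$, we have
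$$dY(g,\nu)=\big\langle(2u^2+\gamma\mu+f'(U))\mathcal G+(4Uu-2u^2-4u)g-(1-\gamma U)\nu\big\rangle .\tag{3.2}$$
Since $U\in C^1$, here $\nu$ may be a measure plus the derivative of a measure. Note that $dY(u_x,\mu_x)=-Y$. Let
$$D(u,\mu)=dY(u_t,\mu_t)-Y=dY(u_t+u_x,\mu_t+\mu_x),\tag{3.3}$$
where $u_t$ and $\mu_t$ stand for their values in (2.1).

Put $h=G*u^2$, $\Pi=G*\mu$ and $Q(x)=\int_0^\infty e^{-2r}(U-u)^2(x-r)\,dr$. Then $U_t=h+\frac\gamma2(\Pi+u^2)$. Integration by parts and Fubini's theorem give
$$\langle2u^2\Pi-(4Uu-2u^2)\Pi'\rangle=2\langle Q\mu\rangle,\qquad\langle2u\Pi'+u_x\Pi\rangle=-\langle U\mu\rangle .$$
Hence $D=D_0+\gamma D_1+\gamma^2D_2+D_f$, where
$$\begin{aligned}
D_0&=\langle2u^2h-(4Uu-2u^2-4u)h'-2u_x(u^2-h)-2Uu^2+\tfrac23u^3+2u^2+\mu\rangle,\\
D_1&=\langle(Q+h-2U-u)\mu+\tfrac43Uu^3-\tfrac56u^4-\tfrac43u^3+2Uu_x(u^2-h)\rangle,\\
D_2&=\langle(\tfrac12\Pi+uU-\tfrac12u^2)\mu-Uu_x\Pi\rangle,\\
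D_f&=\langle f'(U)(h+\tfrac\gamma2\Pi+\tfrac\gamma2u^2)-f(U)\rangle .
\end{aligned}\tag{3.4}$$

The next identity is the basis of the paper.

**Proposition 3.1.** *Let $p=u+u'-\frac13uU$ and $\eta=u-h$. For every admissible state,*
$$D_0=6\|p\|^2-4\langle p(\eta+2\eta')\rangle+3\|\eta'\|^2+\langle\mu-u_x^2\rangle\ \ge\ \tfrac15\big(\|p\|^2+\|\eta'\|^2\big)+\langle\mu-u_x^2\rangle .\tag{3.5}$$

*Proof.* By continuity we may take $u\in C_c^\infty$ and $\mu=u'^2$. Put
$$r=u-u''-u^2=A\eta,\qquad\sigma=4(u+u')-\tfrac23U^2 .$$
For $\gamma=0$ and a smooth decaying function $\xi$, the variation $g=\xi'$, $\nu=2u'\xi''$ gives
$$\begin{aligned}
dY&=\langle-2u^2\xi+(4Uu-2u^2-4u)\xi'-2u'\xi''\rangle\\
&=\langle\sigma A\xi\rangle+2\langle r(\xi+\xi')\rangle-4\langle p(\xi+2\xi')\rangle .
\end{aligned}\tag{3.6}$$
To check the second equality, note that the terms in $u^2$ agree. The terms containing $U$ agree because $\langle U^2A\xi\rangle=2\langle uU(\xi-\xi')\rangle$. The linear terms agree by integration by parts.

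Since $u_t+u_x=\eta'$, we obtain $D_0$ by taking $\xi=\eta$. We have $2\langle(\eta+\eta')A\eta\rangle=3\|\eta'\|^2$. Furthermore,
$$\begin{gathered}
\langle r(u+u')\rangle=\langle\tfrac32u'^2-\tfrac23u^3\rangle,\qquad\langle rU^2\rangle=\langle3Uu^2-u^3-U^2u^2\rangle,\\
\|p\|^2=\langle u'^2-\tfrac13Uu^2-\tfrac13u^3+\tfrac19U^2u^2\rangle .
\end{gathered}$$
Therefore $\langle\sigma r\rangle=6\|p\|^2$, which proves the identity. The inequality follows from $\|\eta+2\eta'\|^2=4\|\eta'\|^2-\|\eta\|^2$ and $6a^2-8ab+3b^2\ge\frac15(a^2+b^2)$. $\square$

For $\gamma=0$, the function $Z(t)$ in (1.3) satisfies $Y=\dot Z-Z$ and $D=\ddot Z-2\dot Z+Z$. By scaling, (3.5) therefore says that $Z$ is log-convex.

**Lemma 3.2.** *Let $\Theta_*=0$ or $\Theta_*=6/(1+11e^x)$, so that $\Psi_*=-\Theta_*'$ is zero or a translate of $\Phi_0$. Let $z=(\varepsilon,m)$ be admissible and put $\mathcal E=\int_x^\infty\varepsilon$. In the first case assume that $\mathcal E\le\frac12$ on $J=\mathbb R$. In the second assume that $\mathcal E(0)=0$ and $\mathcal E\le\frac12$ on $J=(0,\infty)$. Then, with an absolute constant $C$,*
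$$\|\mathcal E\|^2+\|\mathcal E^2\|^2+\|G*\varepsilon^2\|^2+\langle e(z)\rangle\le C\,D_0(\Psi_*\oplus z).$$

*Proof.* For the state $\Psi_*\oplus z$, put
$$\rho=U+U'-\tfrac16U^2=\mathcal E'+(1-\tfrac13\Theta_*-\tfrac16\mathcal E)\mathcal E .$$
Since $\rho'=-p$, we have $\|\rho\|\le2\|p\|$. We claim that
$$\|\mathcal E\|+\|\mathcal E'\|+\|\mathcal E^2\|\le C\|\rho\| .\tag{3.7}$$

On $J$ we have $\Theta_*\le\frac12$. Multiplying $\rho$ by $e^x\mathcal E$ and by $-e^x\mathcal E_-^2$, we find
$$\int_Je^x\rho\,\mathcal E\ge\tfrac14\int_Je^x\mathcal E^2,\qquad-\int_Je^x\rho\,\mathcal E_-^2\ge\tfrac16\int_Je^x\mathcal E_-^4 .$$
These bounds and the formula for $\rho$ prove (3.7) on $J$.

It remains to treat $x<0$ in the second case. There $\rho_*=\mathcal E'-\mathcal E-\frac16\mathcal E^2$ satisfies $|\rho-\rho_*|\le Ce^x|\mathcal E|$. As $\mathcal E(0)=0$,
$$\int_{-\infty}^0e^x\rho_*^2=\int_{-\infty}^0e^x\big[\mathcal E'^2+\mathcal E^2(2+\tfrac49\mathcal E+\tfrac1{36}\mathcal E^2)\big].$$
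The last quadratic polynomial has negative discriminant. Hence, for a large absolute constant $L$,
$$\int_{-\infty}^0e^x(\mathcal E'^2+\mathcal E^2+\mathcal E^4)\le C\|\rho\|^2+C\int_{-L}^0\mathcal E^2 .$$
If $\|\rho\|$ is below a small absolute constant, Gronwall's inequality gives $|\mathcal E|\le C\|\rho\|$ on $[-L,0]$. Otherwise we absorb the last integral by means of $\mathcal E^2\le\delta\mathcal E^4+\delta^{-1}$, and the constant is at most $C\|\rho\|^2$. This proves (3.7).

Finally, $\eta=\varepsilon-G*(2\Psi_*\varepsilon+\varepsilon^2)$ and $|G'*\varepsilon^2|\le G*\varepsilon^2$. Thus $\|G*\varepsilon^2\|+\|\varepsilon'\|\le C(\|\eta'\|+\|\varepsilon\|)$, and (3.5) completes the proof. $\square$

We now choose $f$ so that the first variation of $Y$ at $\Phi$ is a multiple of that of the energy.

**Lemma 3.3.** *One can choose $f$ such that $\|f\|_{C^3}\le C\gamma$, $|f'(\Theta)|\le C\gamma e^{-|x|}$, and*
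$$dY(g,2\Phi'g')=4\int gA\Phi\qquad\text{at }(\Phi,\Phi'^2).$$

*Proof.* By (3.2), the requirement is
$$f'(\Theta)=4e^{-x}(A\Phi)'-2\Phi^2-\gamma\Phi'^2-(1+\partial)(4\Theta\Phi-2\Phi^2-4\Phi)-2(1+\partial)^2\big((1-\gamma\Theta)\Phi'\big).$$
By (2.3), the right side is analytic in $(\tau,\gamma)$ for $|\tau|\le1$ and vanishes at $\tau=\pm1$. Also $\Theta$ is an analytic coordinate on $[-1,1]$. So the formula defines $f'$ on $[0,\Theta(-\infty)]$.

For $\gamma=0$ the right side is zero. Indeed, at $u=\Phi_0$ we have $r=p=0$ and $e^x\sigma=-4\Phi_0'$, so (3.6) already equals $4\int\xi'A\Phi_0$. Hence $f'=O(\gamma)$ in $C^2$. We set $f(0)=0$ and extend $f$ to the line. $\square$

Taking $g=\Phi'$ in Lemma 3.3 shows that $Y(\Phi,\Phi'^2)=0$. Consequently
$$V(z)=Y(\Phi\oplus z)-4\int\varepsilon A\Phi$$
has no constant or linear part. With $U=\Theta+\mathcal E$, it equals
$$\big\langle(2U-2\Phi-2-\tfrac23\varepsilon)\varepsilon^2+4\Phi\mathcal E\varepsilon+2\gamma\Phi'\mathcal E\varepsilon_x+f(U)-f(\Theta)-f'(\Theta)\mathcal E-(1-\gamma U)m\big\rangle .\tag{3.8}$$
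By (2.5) and (3.3),
$$dV[z](X(z))=D(\Phi\oplus z)-4B(z).\tag{3.9}$$
In particular, $D(\Phi\oplus z)$ has no constant or linear part either.

**Proposition 3.4.** *There are absolute constants $\gamma_0,\theta>0$ with the following property. For $0\le\gamma\le\gamma_0$ and every admissible state there is $\Psi$, either zero or a translate of $\Phi$, such that*
$$D(u,\mu)\ge\theta\,\langle e[u-\Psi]\rangle .$$

*Proof.* If $U<\frac12$ everywhere, take $\Psi=\Psi_*=0$. Otherwise translate so that $0$ is the last point where $U=\frac12$; this multiplies both sides of the inequality by the same factor. Let $\Psi$ and $\Psi_*$ be the translates of $\Phi_\gamma$ and $\Phi_0$ with $\int_0^\infty\Psi=\int_0^\infty\Psi_*=\frac12$. In both cases $z=(u,\mu)\ominus\Psi$ satisfies the hypothesis of Lemma 3.2. This settles $\gamma=0$.

For $\gamma>0$, put
$$a_n=\|\mathcal E\|_{H^1(I_n)},\qquad b_n=m(I_n)^{1/2},\qquad t_n=a_n+b_n+a_n^2+\gamma b_n^2,\qquad\mathcal T=\sum e^nt_n^2 .$$
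Lemma 3.2 gives
$$\mathcal T\le C\big(D_0(\Psi_*\oplus z)+\gamma^2\langle m\,G*m\rangle\big).\tag{3.10}$$

Substitute $u=\Psi+\varepsilon$ and $\mu=\Psi'^2+2\Psi'\varepsilon_x+m$ in (3.4) and expand, using Taylor's formula for $f$. Assign degree one to $\mathcal E,\varepsilon,\varepsilon_x$ and degree two to $m$. The terms of degrees zero and one cancel, both in $D(\Psi\oplus z)$ and in $D_0(\Psi_*\oplus z)$. Therefore the difference of these two quantities is a sum of terms of degree $d\in\{2,3,4\}$, each carrying a factor $O(\gamma)$.

Three of these terms are nonnegative: the quartic part of $\gamma\langle Q\mu\rangle$, the term $\gamma\langle m\,G*\varepsilon^2\rangle$, and the term $\frac12\gamma^2\langle m\,G*m\rangle$. We estimate all the others on unit intervals, using
$$\|\mathcal E\|_{L^\infty(I_n)}+\|\varepsilon\|_{L^2(I_n)}\le Ca_n,\qquad\|\varepsilon_x\|_{L^2(I_n)}\le b_n,\qquad\|\varepsilon\|_{L^\infty(I_n)}\le C(a_n+a_n^{1/2}b_n^{1/2}).$$
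Apart from its factor $\gamma$ or $\gamma^2$, each term is bounded by sums of the form
$$C\sum_{n,k}e^ne^{-|n-k|}M_nM_k'.$$
Here $M$ and $M'$ are monomials in $a,b$ of total degree $d$, coming from the factors outside and inside a convolution. Let $j$ be the total power of $b$ in $MM'$. By the definition of $t_n$,
$$a_n\le t_n^{2/d},\qquad b_n\le\gamma^{-(1-2/d)}t_n^{2/d}.$$
If $M$ has positive degree, Hölder's inequality and (2.8) bound the sum by $C\gamma^{-j(1-2/d)}\mathcal T$. If $M$ has degree zero, the outer factor is $O(e^{-|x|})$, by inspection of (3.4) and Lemma 3.3. The same bound then holds because $\sum_ne^ne^{-|n|}e^{-|n-k|}\le Ce^k$.

The worst cases in (3.4) are as follows.

| degree | factor | largest $j$ | attained by | bound |
|---|---|---|---|---|
| 2 | $\gamma$ | any | | $\gamma\mathcal T$ |
| 3 | $\gamma$ | $5/2$ | $\varepsilon m$ | $\gamma^{1/6}\mathcal T$ |
| 3 | $\gamma^2$ | $3$ | $\Psi'\varepsilon_x\,G*m$ | $\gamma\mathcal T$ |
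| 4 | $\gamma$ | $3/2$ | $\mathcal E\varepsilon_x\varepsilon^2$ | $\gamma^{1/4}\mathcal T$ |
| 4 | $\gamma^2$ | $3$ | $\varepsilon^2m$, $\mathcal E\varepsilon_x\,G*m$ | $\gamma^{1/2}\mathcal T$ |

Hence
$$D\ge D_0(\Psi_*\oplus z)+\tfrac12\gamma^2\langle m\,G*m\rangle-C\gamma^{1/6}\mathcal T,$$
with $C$ absolute. For small $\gamma$, the proposition now follows from (3.10). $\square$

From now on, $0\le\gamma\le\gamma_0$.

**Theorem 3.5.** *Let $(u,\mu)$ be a generalized solution defined for all $t\in\mathbb R$, and let $c>0$. Suppose that $y(t)$ is locally bounded, that $y(t)\le ct+o(|t|)$ as $t\to\pm\infty$, and that*
$$e(t,\{x>y(t)+R\})\le Ce^{-4R/3}\qquad(t\in\mathbb R,\ R\ge0).$$
*Then $\mu=u_x^2$, and either $u=0$ or $u=c\Phi(x-ct-a)$ for some $a$.*

*Proof.* For $c'>0$, let $Y_{c'}(t)=Y(u/c',\mu/c'^2)$. The function $U$ is $C^1$ in $(t,x)$, and $\int e^{7x/6}de$ is locally bounded in $t$. So the chain rule (3.2) applies, and
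$$\frac d{dt}\big(e^{-c't}Y_{c'}\big)=c'e^{-c't}D(u/c',\mu/c'^2)\ge0 .$$
Also $|Y_{c'}|\le C\langle e\rangle\le Ce^{y(t)}$.

If $c'>c$, then $e^{-c't}Y_{c'}\to0$ as $t\to+\infty$, and so $Y_{c'}\le0$. If $c'<c$, we let $t\to-\infty$ and get $Y_{c'}\ge0$. By continuity in $c'$, $Y_c$ vanishes identically. Thus $D(u/c,\mu/c^2)=0$ for almost every $t$.

By Proposition 3.4, for such $t$ we have $\mu=u_x^2$, and $u$ is zero or a translate of $c\Phi$. Continuity and conservation of energy extend this to all $t$. Then (2.1) gives $u_t=-cu_x$. $\square$

## 4. The speed of a modulated solitary wave

A general $H^1$ solution is not admissible, so we cut it off at a distance $R$ ahead of the solitary wave. For a modulated solution, put
$$\mathcal K=\int\omega(x-q-R)\,d\hat e .$$

**Proposition 4.1.** *Given $E$, there are $\theta_1,C_1>0$ with the following property. For each large integer $R$ there are $\delta_R,C_R>0$ such that, if a generalized solution of energy at most $E$ is modulated on an interval where $\mathcal N+(c-1)^2\le\delta_R^2$, then*
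$$\frac d{dt}\big(4E_\Phi\log c+\mathcal V\big)\ge\theta_1\mathcal N-C_1e^R\mathcal K\tag{4.1}$$
*for a function $\mathcal V$ satisfying $|\mathcal V|\le C_R\mathcal N$.*

*Proof.* Constants $C$ may depend on $E$ but not on $R$. Let $\chi$ be a smooth cutoff, equal to $1$ for $x\le R$ and to $0$ for $x\ge R+1$. Put
$$\tilde z=(\tilde\varepsilon,\tilde m)=\big(\chi\varepsilon,\ \chi^2m+(\chi\chi'\varepsilon^2)_x-\chi\chi''\varepsilon^2\big).$$
This is an admissible state, because $\tilde m-\tilde\varepsilon_x^2=\chi^2(m-\varepsilon_x^2)$. Let $N^2=\langle e(\tilde z)\rangle$ and $\mathcal V=V(\tilde z)$. We have
$$N^2\le Ce^{2R}\mathcal N,\qquad\mathcal N\le C(N^2+\mathcal K).$$
Thus $N$ is as small as we wish. By the orthogonality conditions,
$$\Big|\int\tilde\varepsilon A\Phi\Big|+\Big|\int\tilde\varepsilon A\Phi'\Big|\le C\mathcal K^{1/2},\qquad|B(z)-B(\tilde z)|\le C\mathcal K .\tag{4.2}$$
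Let $\tilde U=\Theta+\int_x^\infty\tilde\varepsilon$. From (3.8) and the bound $|\int_x^\infty g|\le e^{-x/2}\|g\|$, we get
$$|\mathcal V|\le CN^2,\qquad\big|dV[\tilde z](g,\nu)+\langle(1-\gamma\tilde U)\nu\rangle\big|\le CN\|g\|,\qquad\|(1-\gamma\tilde U)\tilde\varepsilon_x\|\le CN .\tag{4.3}$$

We first show that
$$N^2\le C\big(D(\Phi\oplus\tilde z)+\mathcal K\big).\tag{4.4}$$
Apply Proposition 3.4 to $\Phi\oplus\tilde z$. Let $\Psi$ be the function it provides, and let $d^2=\langle e[\Phi+\tilde\varepsilon-\Psi]\rangle$. If $d\ge N$ we are done. Otherwise $\|\Psi-\Phi\|\le2N$, so $\Psi=\Phi(\cdot-a)$ with $|a|\le CN$. Then $\|\tilde\varepsilon+a\Phi'\|\le d+Ca^2$. Pairing with $A\Phi'$ and using (4.2), we get $|a|\le C(d+\mathcal K^{1/2})$. Since $N\le d+C|a|$, (4.4) follows.

Next, write
$$\tilde z_s=X(\tilde z)+\alpha X^{\rm tr}(\tilde z)-\beta X^{\rm sc}(\tilde z)+(g,\nu).$$
Comparison with (2.4) shows that
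$$\begin{aligned}
g&=(1-\chi)(\partial_xP_{\tilde z}-\alpha\Phi'+\beta\Phi)-\chi\,\partial_x(P_z-P_{\tilde z})+g_0,\\
\nu&=-2\cdot1_{x<R}\,\varepsilon_x(P_z-P_{\tilde z})+\nu_0+\partial_x\nu_1 .
\end{aligned}$$
Here $g_0,\nu_0,\nu_1$ are supported in $[R,R+1]$. The function $g_0$ is a sum of bounded multiples of $\varepsilon$ and $\varepsilon_x$. The measures $\nu_0,\nu_1$ are sums of bounded multiples of $m$ and of products of two of
$$\varepsilon,\quad\varepsilon_x,\quad P_z,\quad\partial_xP_z,\quad P_{\tilde z},\quad(|\alpha|+|\beta|)e^{-R}.$$
By (2.8) with $p=2$ and the weight $\omega(\cdot-R)$,
$$\|g_0\|^2\le Ce^R\mathcal K,\qquad|\nu_0|(\mathbb R)+|\nu_1|(\mathbb R)\le C(\mathcal K+e^{-2R}\mathcal N).$$

The source of $P_{\tilde z}$ is supported in $x\le R+1$, and that of $P_z-P_{\tilde z}$ in $x\ge R$. We apply (2.8) to them with the weights $e^{4(x-R)/3}$ and $e^{-(x-R)}$ respectively. This gives
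$$\|(1-\chi)\partial_xP_{\tilde z}\|^2+\|\chi(P_z-P_{\tilde z})\|^2+\|\chi\,\partial_x(P_z-P_{\tilde z})\|^2\le Ce^R\mathcal K .$$
Also $\|(1-\chi)(\alpha\Phi'-\beta\Phi)\|^2\le Ce^{-R}\mathcal N$. Therefore (4.3) yields
$$|dV[\tilde z](g,\nu)|\le CN\big(e^R\mathcal K+e^{-R}\mathcal N\big)^{1/2}+C\big(e^R\mathcal K+e^{-R}\mathcal N\big).\tag{4.5}$$

For the modulation terms, the identity $dY(u_x,\mu_x)=-Y$ gives
$$dV[\tilde z](X^{\rm tr}(\tilde z))=-\mathcal V-4\int\tilde\varepsilon A\Phi+4\int\tilde\varepsilon A\Phi'=O(N^2+\mathcal K^{1/2}).$$
By (4.3), $dV[\tilde z](X^{\rm sc}(\tilde z))=O(N)$. Moreover $\frac d{ds}(4E_\Phi\log c)=4B(z)$ by (2.6). Combining these facts with (3.9), (4.2) and (4.5), we obtain
$$\frac d{ds}\big(4E_\Phi\log c+\mathcal V\big)\ge D(\Phi\oplus\tilde z)-C\mathcal N^{1/2}(N^2+\mathcal K^{1/2})-C\mathcal NN-C\mathcal K-|dV[\tilde z](g,\nu)| .$$
Now (4.4), (4.5) and Young's inequality give (4.1), if we take first $R$ large and then $\delta_R$ small. $\square$

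## 5. Long time behaviour in the cones $x>vt$

Let $(u,\mu)$ be a generalized solution on $[0,\infty)$. For $n\ge1$, we say that $(H_n)$ holds if there are numbers $c_j>0$ and $C^1$ functions $q_j$, $1\le j\le n$, with the following properties as $t\to\infty$.

1. $\dot q_j\to c_j$, and $q_j-q_{j+1}\to\infty$.
2. For every $R$, $\ e\big[u-\sum_{j\le n}c_j\Phi(\cdot-q_j)\big](\{x>q_n-R\})\to0$.
3. For large $t$ the solution is modulated with parameters $c_n(t)\to c_n$ and $q_n(t)$, and the corresponding function $\mathcal N=\mathcal N_n$ is integrable in time.

Let $\zeta$ be a smooth cutoff, equal to $1$ for $x\le0$ and to $0$ for $x\ge1$. The energy behind the last wave is measured by
$$e^\flat=\zeta(x-q_n)\,e[u-c_n(t)\Phi(\cdot-q_n)].$$
The hypothesis $(H_0)$ is empty, and we put $e^\flat=e$, $q_0=+\infty$, $\mathcal N_0=0$ in that case.

**Proposition 5.1.** *Assume $(H_n)$. Then either $e^\flat(t,\{x>vt\})\to0$ for every $v>0$, or $(H_{n+1})$ holds with the same first $n$ waves.*

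*Proof.* Suppose that $e^\flat(t,\{x>v_1t\})\not\to0$ for some $v_1>0$. Fix $v_0\in(0,v_1)$, with $v_0<c_n$ if $n\ge1$.

*Step 1. The front.* Let $\lambda^\flat(x)=e^\flat([x-1,x+1])^{1/2}$. For every $C^1$ path $\ell(t)$,
$$\frac d{dt}\int\psi(x-\ell)\,de^\flat\le\int\omega(x-\ell)\big(C_0\lambda^\flat-\dot\ell\big)\,de^\flat+C\mathcal N_n .\tag{5.1}$$
To see this, test (2.7) with $\psi(x-\ell)\zeta(x-q_n)$. The part of $F_0$ which involves only points $x\le q_n$ is estimated as in Lemma 2.2, using unit intervals with an endpoint at $q_n$. Every other flux or source term is supported in $[q_n,q_n+1]$ or contains a factor decaying like $e^{-|x-q_n|}$. These terms are $O(\mathcal N_n)$, by (2.8).

Fix a large time $T$, and define
$$x^*(t)=\sup\{x:C_0\lambda^\flat(t,x)\ge v_0/8\},\qquad y(t)=v_0t+\max\Big(0,\sup_{T\le s\le t}\big(x^*(s)-v_0s\big)\Big),$$
with $\sup\emptyset=-\infty$. Then $y\ge x^*$, and $y-v_0t$ is nondecreasing. If $n\ge1$, property 2 gives $q_n-x^*\to\infty$. Since $c_n>v_0$, we also have $q_n-y\to\infty$.

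Apply (5.1) on $[t',t]$ with $\ell(s)=y(t)+R-\frac12v_0(t-s)$. The integrand on the right is nonpositive for $x>y(s)$. For $x\le y(s)$ we have $\omega(x-\ell(s))\le e^{-\frac43(R+v_0(t-s)/2)}$. Letting first $t\to\infty$ and then $t'\to\infty$, we find
$$e^\flat(t,\{x>y(t)+R\})\le Ce^{-4R/3}+o(1),\qquad\text{uniformly in }R\ge0 .\tag{5.2}$$
Next take $\ell$ constant in (5.1). As $\omega\le\frac43\psi$, Gronwall's inequality and (5.2) give $R_0$ such that, for large $t$,
$$x^*(s)\le y(t)+R_0\qquad(t\le s\le t+1).\tag{5.3}$$

Thus $\Delta(S)=\limsup_{t\to\infty}(y(t+S)-y(t))$ is finite and subadditive. Let
$$c_*=\lim_{S\to\infty}\Delta(S)/S=\inf_{S>0}\Delta(S)/S\ \ge\ v_0 .$$
If $c_*=v_0$, then $y(t)/t\to v_0$, and (5.2) contradicts the choice of $v_1$. Hence $c_*>v_0$. By scaling we may assume that $c_*=1$.

*Step 2. Limit profiles.* Call a sequence $t_k\to\infty$ *fast* if, for some $C$ and some $S_k\to\infty$,
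$$y(t_k)-y(t_k-s)\ge s-C(1+\sqrt s)\qquad(0\le s\le S_k).$$
Fast sequences exist. Given $k$, choose a very long and late interval on which the mean slope of $y$ exceeds $1-\frac12k^{-2}$. Let $t_k$ maximize $y(t)-(1-k^{-2})t$ on this interval, up to an error $1$. By (5.3), $t_k$ is at distance at least $k$ from the left endpoint. So we can take $S_k=k$.

Let $t_k$ be any fast sequence. We claim that along a subsequence, for some $a$,
$$\int e^{-|x|}\,de\big[u(t_k,\cdot+y(t_k))-\Phi(\cdot-a)\big]\to0 .\tag{5.4}$$
Pass to a limit of the solutions $(u,\mu)(t_k+s,\ y(t_k)+x)$. Put $\bar y(s)=\limsup_k(y(t_k+s)-y(t_k))$. Then $\bar y(s)\le s+o(|s|)$. For $s<0$ this holds because the sequence is fast, and for $s>0$ because $c_*=1$. Since $q_n-y\to\infty$, (5.2) shows that the limit satisfies the hypothesis of Theorem 3.5 with $\bar y$ and $c=1$.

The limit is not zero. Indeed, choose $s$ with $s-C(1+\sqrt s)>v_0s$. Then $y-v_0t$ increases on $[t_k-s,t_k]$. So at some time in this interval, $C_0\lambda^\flat\ge v_0/8$ at a point within bounded distance of $y(t_k)$.

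Therefore the limit is $\Phi(x-s-a)$, and its measure $\mu$ equals $u_x^2$. This last fact and the vague convergence of the measures give (5.4).

*Step 3. A Lyapunov function.* Fix a fast sequence satisfying (5.4). Choose $L>|a|+2$ so large that $C_0\|c\Phi\|_{H^1(|x|>L-1)}\le v_0/16$ for $c\le2$, and also for $c\le2c_n$ if $n\ge1$. We will fix a large $R$ below, and then a small $\delta\le\delta_R$.

For large $k$, the solution is modulated at time $t_k$ with $\mathcal N+|c-1|=o(1)$. Let $[t_k,T_k)$ be the maximal interval on which it remains modulated with $\mathcal N+(c-1)^2<\delta^2$. On this interval $\dot q>\max(v_0,\frac34)$, and
$$q\le y\le q+L .\tag{5.5}$$
The first inequality holds because $q\le x^*$. The second holds at $t_k$. If it holds at time $t$, then (5.3) gives $x^*\le q+L+R_0$ on $[t,t+1]$, and the smallness of $\mathcal N$ improves this to $x^*\le q+L$. As $\dot q>v_0$, the inequality persists.

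Since there is a solitary wave at $q$, we have $e^{q-q_n}\le C\mathcal N_n$. Let $\mathcal I=\int\psi(x-q-R)\,d\hat e$. We claim that for large $R$,
$$\dot{\mathcal I}\le-\tfrac14\mathcal K+C_2e^{-4R/3}\mathcal N+C_R\mathcal N_n,\tag{5.6}$$
with $C_2$ independent of $R$.

By (2.7), $\dot{\mathcal I}=-\dot q\,\mathcal K+\int\omega(F_0+F_1)+\int\psi\Sigma$. We estimate $F_0$ by Lemma 2.2, in three regions.

- On $(q+L,q_n-L)$ we have $C_0\lambda\le\frac14$, by (5.5) and the choice of $L$.
- For $x\le q+L$ we have $\omega(x-q-R)\le Ce^{-4R/3}e^{-|x-q|}$.
- For $x\ge q_n-L$ we have $\omega(x-q-R)\le C_Re^{q-q_n}$.

For $F_1$ and $\Sigma$ we use (2.8) and the elementary bounds
$$\psi(x-R)e^{-|x|}\le C\omega(x-R)e^{-\min(|x|,R)},\qquad\int\frac{\psi(x-R)^2e^{-2|x|}}{\omega(x-R)}\,dx\le Ce^{-4R/3}.$$
Splitting at a large distance from $q$, independent of $R$, we see that these terms contribute at most $\frac14\mathcal K+Ce^{-4R/3}\mathcal N$. This proves (5.6).

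Now fix $R$ so large that $4C_1C_2e^{-R/3}\le\theta_1/2$. By (4.1) and (5.6),
$$\frac d{dt}\big(4E_\Phi\log c+\mathcal V-4C_1e^R\mathcal I\big)\ge\tfrac12\theta_1\mathcal N-C_R\mathcal N_n .$$
Let $\mathsf E=\psi(\infty)E_\Phi\sum_{j\le n}c_j^2$. By property 2, $\mathcal I\ge\mathsf E-o(1)$ on $[t_k,T_k)$. By property 2, (5.2) and (5.4), $\mathcal I(t_k)=\mathsf E+o(1)$. Since $\mathcal N_n$ is integrable, we conclude that
$$4E_\Phi\log c(t)+\mathcal V(t)\ge\tfrac12\theta_1\int_{t_k}^t\mathcal N-o(1)\qquad(t_k\le t<T_k),\tag{5.7}$$
where $o(1)$ refers to $k\to\infty$.

*Step 4. The wave persists.* By (5.7) and (2.6),
$$\int_{t_k}^{T_k}\mathcal N\le C,\qquad\dot q\ge1-o(1)-C\mathcal N^{1/2}.$$
So on each subinterval of $[t_k,T_k)$ of length $s$, the function $q$ increases by at least $(1-o(1))s-C\sqrt s$.

Suppose that $T_k<\infty$ for infinitely many $k$. In view of (5.5) and the fact that $t_k$ is fast, these $T_k$ form a fast sequence. By Step 2 and the local uniqueness of the modulation parameters, $\mathcal N+(c-1)^2\to0$ along a subsequence of the $T_k$. But this quantity equals $\delta^2$ at $T_k$, a contradiction.

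Thus $T_k=\infty$ for some $k$, and $\mathcal N$ is integrable. By (2.7) it is Lipschitz in $t$, so $\mathcal N\to0$. By (2.6), $c(t)$ converges and $\dot q$ has the same limit. By (5.5), this limit is $c_*$.

Put $q_{n+1}=q$ and $c_{n+1}=c_*$. Properties 1 and 3 are now established. Property 2 follows near $q$ from $\mathcal N\to0$, between $q$ and $q_n$ from (5.2), and further to the right from $(H_n)$. $\square$

**Theorem 5.2.** *Let $0\le\gamma\le\gamma_0$, and let $(u,\mu)$ be a generalized solution on $[0,\infty)$. There is an empty, finite or infinite sequence $c_1\ge c_2\ge\dots>0$ with $E_\Phi\sum c_j^2\le E$, and there are $C^1$ functions $q_j$ with $\dot q_j\to c_j$ and $q_j-q_{j+1}\to\infty$, such that for every $v>0$,*
$$e\Big[u-\sum_{c_j\ge v}c_j\Phi(\cdot-q_j)\Big](\{x>vt\})\to0\qquad\text{as }t\to\infty .$$

*Proof.* Apply Proposition 5.1 repeatedly, starting from $(H_0)$. Property 1 orders the speeds, and property 2 gives the bound on $\sum c_j^2$.

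If the process stops at $n$, the assertion follows from the first alternative in Proposition 5.1 and from property 2. Otherwise $c_j\to0$. Given $v$, choose $n$ with $c_n<v$. Then $q_n(t)<vt$ for large $t$, and property 2 applies. In both cases, the waves with $c_j<v$ tend to zero in $H^1(x>vt)$. $\square$

## 6. Long time behaviour on the whole line

By the symmetry $u\mapsto-u(t,-x)$, Theorem 5.2 also produces waves of negative speed in the cones $x<-vt$. We collect both families in one list $(c_j,q_j)$. Let
$$H=\int\mathcal H,\qquad H_\Phi=\int\big(\kappa\Phi^3+\gamma\Phi\Phi'^2\big)>0 .$$

**Theorem 6.1.** *Let $0\le\gamma\le\gamma_0$, and let $u$ be a conservative solution of (1.1) on $[0,\infty)$. Then there are at most countably many speeds $c_j\ne0$ and $C^1$ functions $q_j$, with $\dot q_j\to c_j$ and $|q_i-q_j|\to\infty$ for $i\ne j$, such that the remainders*
$$r_v(t)=u(t)-\sum_{|c_j|\ge v}c_j\Phi(\cdot-q_j(t))$$
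*satisfy:*

(a) $\lim_{t\to\infty}\|r_v(t)\|_{H^1(|x|>vt)}=0$ *for every $v>0$;*

(b) $\lim_{v\to0}\limsup_{t\to\infty}\|r_v(t)\|_{L^\infty(\mathbb R)}=0$;

(c) $E_\Phi\sum c_j^2\le E$ *and* $H_\Phi\sum c_j^3=H$.

*Proof.* Part (a) and the inequality in (c) follow from Theorem 5.2, applied in both directions. For the rest we may assume, by scaling, that $E\le1$. It suffices to prove that for $0<v<1$,
$$\limsup_{t\to\infty}\ \sup_{|x|\le vt}|u(t,x)|\le Cv^{1/50}.\tag{6.1}$$
Indeed, (6.1) and (a) give (b). As $|\mathcal H|\le|u|\,e$, (6.1) and Theorem 5.2 also give the formula for $H$.

Let $\varphi$ be a smooth nondecreasing function which passes from $0$ to $1$ on a short interval around the origin, and put
$$H(t,x)=\int\varphi(\cdot-x)\,\mathcal H(t).$$
The constants below do not depend on $\varphi$. Since $\mathcal J\ge P^2-P_x^2\ge0$, the function $H(t,x)$ is nondecreasing in $t$. It is also bounded. Integrating its time derivative in $t$ and $x$, we get
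$$\int_{t/2}^{2t}\int_{|x|\le12vt}(P^2-P_x^2)\le Cvt\qquad\text{for large }t .\tag{6.2}$$

Suppose that $|u(x_0)|=\Lambda$ at some time. Then on the interval $|x-x_0|\le\Lambda^2/4$, the function $u$ has constant sign and $|u|\ge\Lambda/2$. Since
$$P^2-P_x^2\ge\int_{-\infty}^xe^{x'-x}u^2\,dx'\int_x^\infty e^{x-x'}u^2\,dx',$$
on this interval we have
$$\int(P^2-P_x^2)\ge\Lambda^{10}/C,\qquad\Big|\int\mathcal H\Big|\ge\Lambda^5/C .\tag{6.3}$$
In the second bound, $\mathcal H$ has constant sign on the interval. By (6.2) and the first bound, there are $t_1\in[t/2,t]$ and $t_2\in[t,2t]$ such that $|u(t_i,x)|\le Cv^{1/10}$ for $|x|\le11vt$.

Fix $v'\in(4v,5v)$ different from all the speeds. Then $2vt<v't_i<10vt$. By Theorem 5.2, the integral of $\mathcal H(t_i)$ over $x>v't_i$ equals $\mathsf H+o(1)$, where $\mathsf H=H_\Phi\sum_{c_j>v'}c_j^3$. Consequently
$$H(t_i,x)=\mathsf H+O(v^{1/10})+o(1)\qquad(|x|\le2vt,\ i=1,2).$$
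By monotonicity in time, the same holds for $H(t,x)$. Subtracting the values at two points and letting $\varphi$ approach a step function, we see that the integral of $\mathcal H(t)$ over any open subinterval of $|x|\le2vt$ is $O(v^{1/10})+o(1)$. The second bound in (6.3) now gives (6.1). $\square$

**Corollary 6.2.** *If $H(u_0)\ne0$, then at least one solitary wave emerges whose speed has the sign of $H$ and satisfies*
$$|c_j|\ge\frac{E_\Phi|H|}{H_\Phi E}.$$

*Proof.* This follows at once from Theorem 6.1 (c). $\square$

**Remark 6.3.** (a) The smallness of $\gamma$ is essential only in Proposition 3.4, which is an inequality for a single state.

(b) We do not claim that the speeds $c_j$ are distinct, or that the remainder tends to zero in $H^1(\mathbb R)$. Theorem 6.1 allows some energy to stay in the region $|x|=o(t)$, with amplitude tending to zero.
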